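\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cg}{\langle}
\newcommand{\cd}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\Mo}{\mathsf{M}}

\title[Instability without the Penrose condition]{Nonlinear instability in the one-dimensional Vlasov-Poisson equation without the Penrose condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A homogeneous solution of the Vlasov-Poisson equation is known to be Lyapunov stable when its velocity profile is symmetric and nonincreasing about its mean, and unstable when it satisfies the Penrose instability condition. We settle all the remaining cases on the circle, for perturbations which are small in $L^1$, and also in $L^\infty$ when the profile is continuous and rapidly decreasing. Every profile which is not symmetric and nonincreasing is unstable, even if it is linearly stable. More precisely, arbitrarily small perturbations come weakly close to any mixture of rearrangements of the profile with the same momentum and energy. The proof accumulates three-wave interactions along a long sequence of plasma echoes, which are triggered by fast beams of very small density.
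\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper determines which homogeneous states of a one-dimensional collisionless plasma are nonlinearly stable. We first recall the model and the two classical criteria.

\subsection{Presentation of the model}
Let $\T=\R/2\pi\Z$, and write $\cg\cdot\cd$ for the mean over $x\in\T$. The density $f(t,x,v)\ge0$ of electrons in a neutralizing background obeys
\begin{gather}
\label{V}\partial_tf+v\partial_xf-\partial_xU\,\partial_vf=0,\\
\label{P}-\partial_x^2U=\rho[f]-\cg\rho[f]\cd,\qquad\rho[f]:=\int_\R f\,dv.
\end{gather}
Smooth compactly supported data give global smooth solutions. These conserve momentum and energy, and $f(t)$ is a rearrangement of $f(0)$. We set
\[
\|f\|:=\int(1+v^2)\cg|f|\cd\,dv,\qquad\Mo(f):=\int\Big(v,\frac{v^2}2\Big)\cg f\cd\,dv .
\]

\subsection{Homogeneous profiles and two stability criteria}
A \emph{profile} is a probability density $\mu(v)$ with $\|\mu\|<\infty$. Each profile is a stationary solution.
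\begin{Def}
The profile $\mu$ is \emph{Lyapunov stable} if $\sup_{t\ge0}\|f(t)-\mu\|_{L^1}\to0$ as $\|f(0)-\mu\|\to0$, among solutions with smooth compactly supported data.
\end{Def}

The first criterion is linear. Following Penrose \cite{Pen}, the linearized equation has a growing mode when $\int\mu(v)(v-\omega)^{-2}dv=k^2$ for some integer $k\ne0$ and some $\omega$ with $\Im\omega>0$. This never happens for a profile with a single hump.

The second criterion is variational, and goes back to Newcomb and to Gardner \cite{Gar}. Let $\mu^*$ be the symmetric nonincreasing rearrangement of $\mu$, centred at the mean $\int v\mu\,dv$. If $\mu=\mu^*$, no rearrangement with the same momentum has less energy.

The gap between the two criteria is wide. If $G_0$ is the standard Gaussian, $\frac23G_0(v)+\frac13G_0(v-1)$ has a single hump but is not symmetric. Profiles with a weak second hump also fall in this gap.

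\subsection{Known results for nonlinear stability and instability}
\subsubsection*{Symmetric nonincreasing profiles} These are Lyapunov stable; see Marchioro--Pulvirenti \cite{MP} and Batt--Rein \cite{BR}.

\subsubsection*{Penrose unstable profiles} For smooth profiles, nonlinear instability is due to Guo--Strauss \cite{GS}, with stronger versions by Han-Kwan--Hauray \cite{HH} and Han-Kwan--Nguyen \cite{HN}. Baradat \cite{Bar} proved an almost Lyapunov instability around any Penrose unstable measure. Baradat, Ertzbischoff and Han-Kwan \cite{BEH} have since extended the theory of Lyapunov instability to such rough profiles. All these proofs follow a growing mode.

\subsubsection*{Penrose stable profiles} Perturbations which are small in a suitable Gevrey norm are Landau damped \cite{MV,BMM,IPWW}. With less regularity, echoes produce norm growth \cite{Bed,Luo}. In $H^s$ with $s<3/2$, Lin and Zeng \cite{LZ} found travelling waves arbitrarily close to any smooth profile. These constructions do not show that a solution can move away from the profile by a fixed amount in $L^1$. We know of no such result for a Penrose stable profile in dimension one.

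\section{New result: the profiles left open by the two criteria}
\subsection{Accessible profiles}
Let $\mathcal C(\mu)$ be the closed convex hull, for $\|\cdot\|$, of the profiles which are equimeasurable with $\mu$. We say that $\nu$ is \emph{accessible} from $\mu$ if $\nu\in\mathcal C(\mu)$ and $\Mo(\nu)=\Mo(\mu)$. Such a profile is compatible with all the conservation laws above.

\subsection{Our new results}
Weak convergence is understood against $C_c(\T\times\R)$.
\begin{Thm}\label{thm:access}
Let $\mu\ne\mu^*$ be a profile and let $\nu$ be accessible from $\mu$. There are solutions $f^k\ge0$ to \eqref{V}--\eqref{P} with smooth compactly supported data, and times $T_k\ge0$, such that
\[
\|f^k(0)-\mu\|\to0\qquad\text{and}\qquad f^k(T_k)\rightharpoonup\nu .
\]
If $\mu$ is continuous and rapidly decreasing, one can also require that $(1+|v|)^\ell(f^k(0)-\mu)\to0$ uniformly, for every $\ell$.
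\end{Thm}

\begin{Thm}\label{thm:class}
A profile is Lyapunov stable if and only if $\mu=\mu^*$. If $\mu\ne\mu^*$, there are solutions with data as in Theorem \ref{thm:access} such that $f^k(T_k)\rightharpoonup\mu^*$.
\end{Thm}

So the variational criterion is sharp, and the Penrose condition plays no role in this notion of stability. The instability is seen by a fixed macroscopic observable $\iint\varphi(v)f$. Apart from integrability, no regularity of $\mu$ is needed.

\begin{Rem}
Our perturbations are small in the norms used by the stability theorems, but their derivatives are large. We do not know whether, in dimension one, they can be taken small in $H^s$ for large $s$. They cannot be taken small in the Gevrey norms of \cite{MV,BMM,IPWW} when those theorems apply. We have no useful bound on $T_k$.
\end{Rem}

\section{Ideas of proof}
\subsection{Sketch of the proof}
\subsubsection*{Repeating a weak interaction} A perturbation creates a field only during the short time when it is not phase mixed. In dimension one, distinct velocities then exchange momentum only at the order of three-wave interactions. Physicists know that such interactions can release free energy \cite{CRS}, but one passage has a tiny effect.

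Suppose that after each passage we could apply the reflection $x\mapsto\alpha(v)-x$. It reverses phase mixing, so that another passage takes place. We call this operation a \emph{junction}, and a succession of passages and junctions a \emph{relay}. By choosing the functions $\alpha$, we make a relay follow any Hamiltonian deformation of $\mu$ which conserves $\Mo$. This is in the spirit of average Hamiltonian theory \cite{HW}.

\subsubsection*{Realizing the junctions} After a long wait $\lambda$, a junction can be imitated by an external kick of size $1/\lambda$. This is a plasma echo \cite{GOM}. We shape the kick with a Blaschke product, so that the whole perturbation comes back at once and no large echo precedes it.

\subsubsection*{Removing the external forces} Over such long times the plasma amplifies errors enormously, and we do not attempt a stability estimate. We prescribe the potential, solve the \emph{linear} equation \eqref{V}, and cancel the error in \eqref{P} with the beats of fast beams. Their ponderomotive action \cite{GM} on the rest of the plasma is removed to all orders by a change of variables. Their mean density is computed with an identity from the theory of the Benney equations \cite{Zak}. The use of high order approximate solutions is inspired by Grenier \cite{Gre}, and the iteration over scales by Nash \cite{Nash}.

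\subsection{Outline of the paper}
Section \ref{sec:relay} defines relays. Section \ref{sec:ideal} builds a relay going from $\mu$ to $\nu$ which solves \eqref{P} approximately. Section \ref{sec:beam} makes the error arbitrarily small, and Section \ref{sec:echo} removes the junctions one at a time. The theorems are deduced in Section \ref{sec:end}. Appendix \ref{app} proves three elementary lemmas.

\section{Presentation of the auxiliary model}\label{sec:relay}
\subsection{Conventions and tools}
We write $g_k(v)$ for the Fourier coefficients of $g(x,v)$ in $x$, and $\{K,g\}=K_xg_v-K_vg_x$. We fix $\ell\ge4$. Potentials have zero mean, and $\partial_x^{-1}$ acts on the nonzero modes.

Our objects are families indexed by a parameter $R\to\infty$, with constants independent of $R$. In an exponent, $C$ is an \emph{absolute} constant. A function is \emph{$D$-bounded} if $|\partial^\beta F|\le C_\beta D^{1+|\beta|}$ for all $\beta$, and \emph{moderate} if it is $R^C$-bounded.

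Our constructions are finite expansions whose order is at our disposal. An error is \emph{negligible} if, for any given $M$, it is $O(R^{-M})$ once the expansions are pushed far enough. The exponents $C$ do not depend on $M$. All expansions come from the next lemma, thanks to which only sizes have to be estimated.

\begin{Lem}\label{lem:it}
Let $\mathfrak B$ be a vector space of families, stable under multiplication by bounded scalars. Let $\mathcal N$ be a polynomial map, of degree independent of $R$, with $\mathcal N(\mathfrak B)\subset R^{-1}\mathfrak B$. For $u_0\in\mathfrak B$, $M$ Picard iterations solve $u=u_0+\mathcal N(u)$ up to an error in $R^{-M}\mathfrak B$.
\end{Lem}

The second lemma describes particles which are too fast to resonate with a potential. Set $c_n(F)=\int F'(v)v^{-n-1}dv$.

\begin{Lem}\label{lem:nr}
Let $\Phi(t,x)$ be $D$-bounded, with $D\ge R$, and let $\Lambda\ge D^4$. On $|p|\ge\Lambda$ there are canonical coordinates $(y,p)$ in which the Hamiltonian $v^2/2+\Phi$ becomes $p^2/2+k(t,p)$, up to a negligible error. They equal $(x,v)$ outside the time support of $\Phi$, and
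\[
v-p=O(D/|p|),\qquad y-x=O(D/p^2),\qquad k=O(D^2/p^2).
\]
Each derivative in $(t,x)$ costs $D$, and each derivative in $p$ gains $1/|p|$. If $F\in C_c^\infty(\R)$ is constant on $[-\Lambda,\Lambda]$, the density of $F(p)$ is
\[
\int F-\sum_{n\le n_0}c_n(F)B_n[\Phi],
\]
where $n_0$ is the order of the expansion and $B_n[\Phi]=O(D^{n+1})$ is a polynomial in $\Phi$ without constant term.
\end{Lem}

\begin{Lem}\label{lem:plateau}
For every $n_0$ there is $\varphi\in C_c^\infty(\R)$, nonnegative and equal to $1$ on $[-1,1]$, with $c_n(\varphi)=0$ for $n\le n_0$.
\end{Lem}

We also use the \emph{weak continuity} of the flow. Let $f^k$ solve \eqref{V} on $[t_0,t_1]$, and \eqref{P} up to errors tending uniformly to zero. Assume $0\le f^k(t_0)\lesssim(1+|v|)^{-4}$ and $f^k(t_0)\rightharpoonup f_0$. Then $f^k(t)$ converges weakly to the solution with datum $f_0$. Indeed the fields are bounded, hence so are the densities, hence the fields are compact. Solutions with bounded density are unique \cite{Loe,Hau}.

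\subsection{Relays}
If $U$ has compact support in time, a solution of \eqref{V} equals $g^\pm(x-vt,v)$ for $\pm t$ large. We call $g^-$ and $g^+$ its incoming and outgoing states. A \emph{junction} is an operator
\[
\mathcal Dg=\sum_kr(v)^{|k|}g_k(v)e^{ik(\alpha(v)-x)},\qquad0\le r\le1,
\]
with $r$ and $\alpha$ smooth. It is the average of $g(\alpha(v)+\xi-x,v)$ over $\xi$, with respect to the Poisson kernel of parameter $r$. So it preserves positivity and $\cg g\cd$, and it is a contraction of $L^\infty$.

\begin{Def}
A \emph{relay} with $n$ junctions consists of potentials $U_0,\dots,U_n\in C_c^\infty(\R\times\T)$, corresponding smooth solutions $f_j\ge0$ of \eqref{V} with compact support in $v$ (the \emph{legs}), and a final time $t_*$. We require that $g^-_{j+1}=\mathcal D_jg_j^+$ for some junctions $\mathcal D_j$. The \emph{residual} is the collection of the functions
\[
\partial_x^2U_j+\rho[f_j]-\cg\rho[f_j]\cd,
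\]
restricted to $t\le t_*$ when $j=n$. It is measured in $L^\infty$.

We also require that there be finitely many velocity intervals at mutual distance at least $1$, the \emph{bands}, such that each $r_j$ is constant on each band and all the $f_j$ equal the same locally constant function outside the bands.
\end{Def}

A \emph{history} is a map obtained by following the particles of a band between two instants, through the flows and the maps $x\mapsto\alpha_j(v)+\xi_j-x$. Here the $\xi_j$ are fixed, $\xi_j=0$ if $r_j=1$, and we use the coordinates $(x-vt,v)$.

A relay has \emph{size $R$} if the following hold:
\begin{itemize}
\item $n<R$, the potentials are supported in $|t|\le R$, and the legs in $|v|\le R$;
\item the $U_j$, $\alpha_j$, $r_j$, $g_j^\pm$ and the histories are $R$-bounded.
\end{itemize}
Up to replacing $R$ by $R^C$, it suffices to bound $U_j,\alpha_j,r_j,g_0^-$ and the \emph{first} derivatives of the histories. The higher derivatives follow by variation of constants.

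\begin{Def}
A \emph{tower} is a sequence of relays with the same $n$ and $t_*$, of sizes $R_q\to\infty$, such that:
\begin{itemize}
\item the residual is $O(R_q^{-M})$ for every $M$;
\item $r\le1-1/R_q$ at the last junction, if $n\ge1$;
\item $|\partial_x^2U_n|\lesssim(1+|t|)^{-3}$, uniformly in $q$.
\end{itemize}
\end{Def}

\section{A relay joining the two profiles}\label{sec:ideal}
Let $\mu$ and $\nu$ be as in Theorem \ref{thm:access}, and fix $\delta>0$. Below, $\tilde\mu\in C_c^\infty(\R)$ is a nonnegative approximation of $\mu$, as accurate as we wish in the norms of that theorem. For an integer $P$ we set $\kappa=P^{-2}$. If $f$ solves \eqref{V}--\eqref{P}, so does
\begin{equation}\label{scaling}
\kappa^{-1}f(Pt,Px,v).
\end{equation}
We may therefore work near $\kappa\tilde\mu$, where the coupling is weak.

\begin{Prop}\label{prop:ideal}
Along a sequence $P\to\infty$ there are relays of size $R=\kappa^{-3}$, with $t_*=2R$ and negligible residual, such that
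\[
|\kappa^{-1}g_0^--\tilde\mu|\le2\delta(1+|v|)^{-\ell},\qquad\|\kappa^{-1}\cg g_n^+\cd-\nu\|_{L^1}\le3\delta .
\]
\end{Prop}

\subsection{A path with constant momentum and energy}
\begin{Lem}\label{lem:path}
There is a smooth path $(\gamma_s)_{0\le s\le1}$ of nonnegative functions in $C_c^\infty(\T\times\R)$, with $\partial_s\gamma=\{K_s,\gamma\}$, such that $\Mo(\gamma_s)$ is constant,
\[
|\gamma_0-\tilde\mu|\le\delta(1+|v|)^{-\ell},\qquad\|\cg\gamma_1\cd-\nu\|_{L^1}\le\delta .
\]
The $K_s$ are trigonometric polynomials in $x$ of bounded degree, with a common compact support.
\end{Lem}
\begin{proof}
The moments of the translates of $\mu^*$ describe a parabola. Since $\mu\ne\mu^*$, the point $\Mo(\mu)$ lies strictly above it, hence inside a triangle with vertices on it. By truncating and sorting step functions, one sees that every profile equimeasurable with $\mu$ is a limit of functions $\mu\circ\tau$, where $\tau$ permutes finitely many adjacent intervals of equal length. So there is a convex combination $\tilde\nu=\sum\theta_i\,\tilde\mu\circ\tau_i$ close to $\nu$. Mixing in small amounts of approximations of the three translates, we get $\Mo(\tilde\nu)=\Mo(\tilde\mu)$ exactly. Let $[-V_0,V_0]$ contain all the velocities involved.

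Add to $\tilde\mu$ two small \emph{reservoirs} $(1+\cos x)\psi(v-v_i)$, $i=1,2$. Here $\psi\ge0$ is an even bump function, and the supports are disjoint and outside $[-V_0,V_0]$. Act on the $i$-th reservoir during a time $s_i$ with the Hamiltonian $\sin x$, cut off in $v$. This changes $\Mo$ by $c\,s_i(1,v_i)+O(s_i^2)$, with $c\ne0$. The two flows commute. By the inverse function theorem, they can compensate any variation of $\Mo$ smaller than some $\delta'>0$.

Cut $\T$ into arcs of lengths $2\pi\theta_i$, and consider the map which applies $\tau_i$ above the $i$-th arc. It is a product of transpositions of adjacent congruent rectangles. Each transposition is a product of three half-turns of rectangles, so it is a limit in measure of compactly supported Hamiltonian maps. Hence there is a time-dependent Hamiltonian $K$, supported in $(0,2\pi)\times[-V_0,V_0]$, which takes $\tilde\mu$ to a function whose mean is arbitrarily close to $\tilde\nu$.

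Now cut $\T$ into $L$ equal columns, and apply $L^{-1}K(Lx,v)$ in one column after the other. For $L$ large, $\Mo$ stays within $\delta'/2$ of its initial value. Approximate this Hamiltonian by trigonometric polynomials, and compensate the variation of $\Mo$ with the reservoirs.
\end{proof}

\subsection{Cubic Hamiltonians}
We consider the functionals
\[
H_A(g)=\sum_{\nn}\int\delta_0(\nn\cdot\vv)A_\nn(\vv)\,g_{n_1}(v_1)g_{n_2}(v_2)g_{n_3}(v_3)\,d\vv .
\]
The sum is over triples of nonzero integers with $n_1+n_2+n_3=0$, and $A_{-\nn}=\overline{A_\nn}$. The kernels are supported in a fixed compact set of triples $\vv$ with distinct entries, and carry the seminorms $\sup|\nn|^{-|\beta|}|\partial^\beta A_\nn|$. On the plane $\nn\cdot\vv=0$ we have
\begin{equation}\label{plane}
(v_2-v_3,\,v_3-v_1,\,v_1-v_2)=u\,\nn\quad\text{for some }u\in\R,
\end{equation}
so the $|n_i|$ are comparable on the support.

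The functional derivative $H_A'(g)$ is a convolution in $v$ of two copies of $g$ with comparable frequencies. One derivative can thus be moved from one copy to the other. By the Cauchy-Schwarz inequality,
\[
\|H_A'(g)\|_{H^{m+1}}\lesssim\|g\|_{H^m}\|g\|_{H^1},\qquad m\ge1 .
\]
Consequently the usual energy method applies to
\begin{equation}\label{limit}
\partial_sg=\{H_A'(g)+K^0(v),g\},\qquad K^0\in C_c^\infty(\R).
\end{equation}
This equation and its linearization are well posed in $C_c^\infty$. A smooth solution on $[0,1]$ persists, and varies continuously, under small time-dependent changes of $(A,K^0)$. The relations $\sum n_i=\nn\cdot\vv=0$ show that \eqref{limit} conserves $\Mo$.

\begin{Lem}\label{lem:marg}
After adding to $\gamma$ an arbitrarily small nonnegative function independent of $s$, it solves \eqref{limit} with $K^0=\cg K_s\cd$ and a smooth family of kernels $A(s)$ involving finitely many $\nn$.
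\end{Lem}
\begin{proof}
Take an interval $I$ far from the supports of $\gamma$ and $K$. Add a small multiple of $\chi(v)(d+\sum_{n=1}^d\cos nx)$, where $\chi$ is a cutoff equal to $1$ on $I$ and $d$ is large. Then $\gamma_n$ is a nonzero constant on $I$ for $0<|n|\le d$.

Let $0<|n_3|\le\deg K$, and let $v_3$ be in the support of $K$. For $n_1$ large and $v_1$ in the middle of $I$, the relation $\nn\cdot\vv=0$ gives $v_2\in I\setminus\{v_1\}$. So there is a kernel, with two velocities in $I$, such that $H_A'(\gamma)=K-K^0$ outside $I$. It remains to produce the difference $K'$, which is supported in the interior of $I$. Put $w_n=K'_{-n}\gamma_n$ for $0<|n|\le d$. Since $K$ and $H_A$ both conserve $\Mo$,
\begin{equation}\label{compat}
\sum_nn\int w_n\,dv=\sum_nn\int v\,w_n\,dv=0 .
\end{equation}

We now use triples in $I^3$. We must write $(w_n)$ as the sum of the three marginals of smooth densities on the planes $\nn\cdot\vv=0$, supported off the diagonal. The reality condition is restored afterwards by symmetrization.

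In the coordinates $(v_1,v_2)$, a density of the form $\partial_{v_1}\partial_{v_2}\Xi$ has vanishing first and second marginals. Its third marginal is a nonzero multiple of the second derivative of that of $\Xi$. By a partition of unity, we obtain all second derivatives of test functions on $I$. Modulo these, the problem is finite dimensional. The obstructions are the families of affine functions $\phi_n=a_n+b_nv$ with $\sum_i\phi_{n_i}(v_i)=0$ on every plane.

For such a family, $b_n/n$ is constant on each triple, hence constant. The triples $\pm(1,1,-2)$, $\pm(1,2,-3)$, $(2,2,-4)$ and $(1,3,-4)$ give $a_{-1}=-a_1$, and then $a_n=na_1$ by induction. So the only obstructions are \eqref{compat}. The construction is linear, hence smooth in $s$.
\end{proof}

\subsection{The effect of one passage}
Write $f(t,x+vt,v)=\kappa g(t,x,v)$. Then \eqref{V}--\eqref{P} becomes
\[
\partial_tg=\kappa\{\mathsf U(t,x+vt),g\},\qquad\mathsf U(t,x)=\sum_{k\ne0}k^{-2}\int g_k(w)e^{ik(x-wt)}dw .
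\]
This is a Hamiltonian system, whose Hamiltonian is $\kappa$ times $H_t(g)=\frac12\cg\mathsf U_x^2\cd$. For $g\in C_c^\infty$, the function $\mathsf U$ decays rapidly in $t$. Picard iteration therefore defines the map $\mathcal S:g^-\mapsto g^+$ as a formal series in $\kappa$, whose coefficients are continuous polynomial maps on $C_c^\infty$.

By the Magnus expansion, $\log\mathcal S$ is the vector field of $\kappa H^{(2)}+\kappa^2H^{(3)}+O(\kappa^3)$. Here $H^{(2)}=\int H_t\,dt$, and $H^{(3)}$ is the time-ordered integral of the bracket of $H_t$ and $H_{t'}$. Up to nonzero constants,
\begin{gather*}
H^{(2)}=\sum_{k\neq0}|k|^{-3}\int|g_k|^2dv,\\
H^{(3)}=\iint_{t'<t}(t-t')\iint g\,\mathsf U_x(t,x+vt)\,\mathsf U_x(t',x+vt')\,dx\,dv\,dt'\,dt .
\end{gather*}
Let us compute the kernel of $H^{(3)}$ at distinct velocities. With $\omega_i=n_i(v_3-v_i)$, the time integral is
\[
\iint_{t'<t}(t-t')e^{i\omega_1t+i\omega_2t'}\,dt'\,dt=-2\pi\,\omega_2^{-2}\,\delta_0(\nn\cdot\vv),
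\]
and $\omega_2=-n_1n_2u$ by \eqref{plane}. The kernel is thus a multiple of $(n_1n_2)^{-3}u^{-2}$. Since $\sum n_i^3=3n_1n_2n_3$, its symmetrization is a nonzero multiple of
\begin{equation}\label{kernel}
(n_1n_2n_3u)^{-2}=n_1^{-2}n_2^{-2}(v_1-v_2)^{-2}.
\end{equation}

Let $\mathcal T_\alpha g=g(x-\alpha(v),v)$. This \emph{shear} preserves $H^{(2)}$, and multiplies the kernel of $H^{(3)}$ by $\exp(-i\sum n_i\alpha(v_i))$. Let $\mathcal E$ be the real span of the differences $H^{(3)}\circ\mathcal T_\alpha-H^{(3)}\circ\mathcal T_\beta$.

\begin{Lem}\label{lem:dense}
Every kernel involving finitely many $\nn$ is a limit of kernels $A$ such that $H_A\in\mathcal E$.
\end{Lem}
\begin{proof}
Take $\alpha_1,\alpha_2,\alpha_3$ with disjoint supports. The third mixed difference of $H^{(3)}\circ\mathcal T_\alpha$ in these directions belongs to $\mathcal E$. Its kernel is a multiple of \eqref{kernel} times $\prod_i(e^{-in_i\alpha_i(v_i)}-1)$, so it is supported at distinct velocities.

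Choose $\alpha_i=\xi_i\chi_i+h\psi_i$, with $\chi_i=1$ on the support of $\psi_i$. In each of the three factors, subtract the value at $h=0$. The product becomes $e^{-i\nn\cdot\xi}\prod_i(e^{-ihn_i\psi_i(v_i)}-1)$.

Average over $\xi\in(2\pi\Z/L)^3$ against $\cos(\nn^0\cdot\xi+c)$, and let $L\to\infty$. Since \eqref{kernel} is $O(|\nn|^{-4})$, only $\nn=\pm\nn^0$ survives. Divide by $h^3$ and let $h\to0$. We obtain any complex multiple of \eqref{kernel} times $\psi_1\psi_2\psi_3$. As \eqref{kernel} does not vanish, these kernels span a dense set.
\end{proof}

\subsection{Proof of Proposition \ref{prop:ideal}}
Let $\mathcal Ig=g(-x,v)$. The symmetry $(t,x)\mapsto(-t,-x)$ gives $\mathcal{ISI}=\mathcal S^{-1}$, and the junctions with $r=1$ are the maps $\mathcal T_\alpha\mathcal I$. So a succession of legs and junctions realizes any product of shears and of maps
\[
(\mathcal T_\beta^{-1}\mathcal S^{-1}\mathcal T_\beta)(\mathcal T_\alpha^{-1}\mathcal S\mathcal T_\alpha).
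\]
(The very first shear is absorbed in $g_0^-$.) In such a map the terms of order $\kappa$ cancel. The term of order $\kappa^2$ is the vector field of $H^{(3)}\circ\mathcal T_\alpha-H^{(3)}\circ\mathcal T_\beta$. The Hamiltonian $K^0$ is realized by a shear of size $\kappa^2$.

By Lemmas \ref{lem:marg} and \ref{lem:dense}, we can approximate $\gamma$ by a solution of \eqref{limit} with the same initial value and piecewise constant coefficients. After a change of time on each piece, the pieces have rational lengths and $H_A$ is an integer combination of the above differences. Let $X$ be the vector field of \eqref{limit} on one piece. A fixed finite word of legs and junctions then acts as a formal map
\[
\mathcal W(g)=g+\kappa^2X(g)+\kappa^3X_3(g)+\cdots .
\]
We repeat it $O(\kappa^{-2})$ times, and look for the $j$-th iterate in the form $\sum_i\kappa^i\gamma^{(i)}(j\kappa^2)$. Then $\gamma^{(0)}$ solves \eqref{limit}. Each further $\gamma^{(i)}$ solves the linearized equation with a known smooth source. So we obtain a sequence of states, bounded in $C_c^\infty$, which is an orbit of $\mathcal W$ up to negligible errors.

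In each leg, take the corresponding truncated formal potential, cut off at $|t|=1/\kappa$. Let the $f_j$ be the exact solutions of \eqref{V} with these potentials and junctions. Transport preserves the $L^\infty$ norm, so they differ negligibly from the formal solutions, and the residual is negligible.

The cancellation at order $\kappa$ also holds for the particle maps, because $(H^{(2)})'$ commutes with the shears. Each word therefore moves the particles by a map which is $\mathrm{Id}+O(\kappa^2)$ in every $C^m$, and the histories are bounded. \qed

\section{Removing the residual}\label{sec:beam}
\subsection{Statement of the result}
For Section \ref{sec:echo} we must allow the last leg to be very long, and to contain fine oscillations. We call $f''$ \emph{hidden} at time $t$ if $\int f''(t,x+\xi(p),p)\,m(p)\,dp$ is negligible whenever $m$ and $R^{20}\xi$ are bounded with all their derivatives.

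\begin{Def}\label{def:adapted}
A relay of size $R^E$, with $E\ge1$ fixed, is \emph{adapted} to the scale $R$ if its velocities are at most $R$ and the following hold.
\begin{itemize}
\item The junctions and the legs $j<n$ obey the bounds of size $R$. Each of these legs has one \emph{window}, centred at $t=0$.
\item The last leg has windows whose centres $t_w$ are at mutual distance at least $R^{200}$. Its potential is $R$-bounded and supported within $R$ of the centres. There are at most $R$ windows in all.
\item In the last leg $f=f'+f''$, where $f''$ is hidden for $t\le t_*$. The function $f'$ is $R^5$-bounded, and is independent of $x$ at distance more than $R^3$ from the centres.
\end{itemize}
\end{Def}
By non-stationary phase, a leg of size $R$ has such a decomposition, with $f''=f-\cg f\cd$ for $|t|\ge R^3$. In particular a relay of size $R$ is adapted.

\begin{Prop}\label{prop:beam}
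There is $N=N(\ell)$ with the following property. An adapted relay with residual at most $R^{-N}$ can be changed into a relay with the same $n$, of size $R^{CE}$, with final time $t_*-1/R$ and negligible residual. Moreover:
\begin{enumerate}
\item $g_0^-$ changes by at most $R^{-1}(1+|v|)^{-\ell}$, and this quantity bounds the legs on the new bands;
\item the last leg changes by at most $R^{-1}$ in the bounded Lipschitz norm, at each time;
\item $U_n$ changes by at most $R^{-20}$ in $C^2$, and only within $R^4$ of the centres;
\item at the last junction, $r$ is unchanged on the old bands and is at most $1-R^{-C}$ on the new ones.
\end{enumerate}
\end{Prop}

The proof occupies the next four subsections. We set
\[
D=R^{10},\qquad Q=\lceil D^3\rceil,\qquad V=R^{C_0},\qquad\eta_0^2=V^2Q^{-2}R^{1-N}.
\]
We write $\eps$ for any quantity $R^C/\sqrt V$ with $C$ independent of $C_0$. The absolute constant $C_0$ is chosen so that all these quantities are at most $R^{-2}$. Then $N$ is chosen large, so that in particular $\eta_0\le V^{-10}$.

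We first mollify $U$ and $f'$ at scale $1/D$, with a kernel having many vanishing moments. We do the same with $U_{xx}+\rho[f']-\cg\rho[f']\cd$, after cutting it off between $t_*-1/R$ and $t_*$, and call the result $S$. These changes are negligible, and $S$ equals the residual up to a negligible error. The functions $U$, $f'$ and $R^NS$ are now $D$-bounded, with constants which depend only on the kernel and on their $L^\infty$ bounds.

Number the windows of all the legs chronologically. In window $w$, put $V_w=V(1+w/R)$ and $\Omega=QV_w$. Take $t_w$ as the origin of time, and set
\[
\theta=Qx-\Omega t,\qquad\eta(t)=\eta_0/\cosh(t/R^3).
\]
In the next two subsections, the intervals $|t|\le D^2$ of the successive windows are placed end to end on a single time axis. Near their endpoints, the unknowns $\chi$ and $G$ below are independent of $(t,x)$ up to negligible errors, so they can be glued.

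\subsection{A fast potential which leaves the plasma undisturbed}\label{sub:fast}
We use trigonometric polynomials in $\theta$ of bounded degree, with coefficients depending on $(t,x,p)$ for $|p|\le\sqrt V$. Bounds are meant to hold after applying $D^{-1}\partial_t$, $D^{-1}\partial_x$ and $\sqrt V\partial_p$ to the coefficients any number of times.

Write $F=F^f+F^s$, where the \emph{slow} part $F^s$ is the mean over $\theta$. Fast parts are measured with the weight $\eta$. Slow parts are measured with the weight $\eta^2$, except for their means in $x$, for which the weight is $\eta_0^2$. Note that $\eta$ is comparable to $\eta_0$ on the supports of $U$, $S$ and $\partial_xf'$.

\subsubsection*{A linear problem} Let $Z=\partial_t+p\partial_x-U_x\partial_p$, where the derivatives also act on $\theta$. Given $F$, we look for $\chi$, vanishing initially, and a slow function $\Psi(t,x)$ of zero mean, such that
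\begin{equation}\label{lin}
Z\chi+\Psi=F .
\end{equation}
The formulas
\begin{gather*}
\chi=-\Omega^{-1}\partial_\theta^{-1}F^f+\partial_x^{-1}\frac{F^s-F^s|_{p=0}}p+\int_{-\infty}^t\cg F^s\cd,\\
\Psi=(F^s-\cg F^s\cd)|_{p=0}
\end{gather*}
solve \eqref{lin} with relative error $\eps$, separately for the fast and the slow parts. Indeed $|p|Q/\Omega\le V^{-1/2}$, and both $\partial_p$ and the division by $p$ gain $V^{-1/2}$. By iteration, \eqref{lin} is solvable up to negligible errors, with these leading terms.

The same gains give uniqueness. If $F$ is negligible, the equation shows that $\chi^f$, $\chi^s-\cg\chi^s\cd$ and $\cg\chi^s\cd$ are $O(\eps)$ times the size of $\chi$. So any polynomially bounded solution is negligible.

\subsubsection*{The nonlinear system} We look for an additional potential $W$, a generating function $\chi$, a beam density $\sigma(t,x)$ and an auxiliary function $G$ such that
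\begin{gather}
\label{E1}Z\chi+W=-\tfrac12\chi_x^2+U(x+\chi_p)-U-U_x\chi_p,\\
\label{E2}ZG+\partial_x\sigma=W_x\partial_pG,\\
\label{E3}W_{xx}+\sigma+\delta\rho+S=0\quad\text{modulo functions of }t,
\end{gather}
where
\[
\delta\rho=\sum_{j\ge1}\frac1{j!}\,\partial_x\!\int\chi_p^j\,\partial_x^{j-1}f'\,dp .
\]
This sum and the Taylor series of $U(x+\chi_p)$ are truncated at a high order.

Equation \eqref{E1} is the Hamilton-Jacobi equation. It says that the canonical map $(x+\chi_p,p)\mapsto(x,p+\chi_x)$ sends the flow of $U$ to the flow of $U+W$. The image of $f$ under this map has density $\int f(x+\chi_p,p)(1+\chi_{xp})\,dp$. This is $\rho[f]+\delta\rho$ up to a negligible error, because $f''$ is hidden. The meaning of \eqref{E2} will appear in the next subsection.

Given a bounded slow function $u(t,x)$ of zero mean, we take
\[
W^f=\eta\,(1+u/R)\cos\theta .
\]
By \eqref{lin} and Lemma \ref{lem:it}, equation \eqref{E1} determines $\chi$ and $W^s$ as polynomials in $u$. We get $\chi^f=\Omega^{-1}\partial_\theta^{-1}W^f+O(\eps\eta/\Omega)$, and hence, modulo functions of $t$,
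\[
W^s=-\tfrac12\Omega^{-2}\big((W^f_x)^2\big)^s+O(\eps\eta^2/\Omega^2).
\]
Every term of $\delta\rho$ contains $\chi_p$. So $\delta\rho^f=O(\eps\eta)$ and $\delta\rho^s=O(\eps\eta^2/\Omega^2)$.

We define $\sigma^f$ by the fast part of \eqref{E3}, so that $\sigma^f=-W^f_{xx}+O(\eps\eta)$. Then \eqref{E2} determines $G$ and $\sigma^s$. To compute them, differentiate \eqref{E2} in $p$:
\[
Z\partial_pG=-\partial_xG+W_x\partial_p^2G .
\]
Using the fast part of \eqref{lin} twice, we find $\partial_pG^f=\Omega^{-2}\partial_x^4W^f+O(\eps\eta/\Omega^2)$. The slow part of \eqref{E2} now gives
\[
\sigma^s=\Omega^{-2}\big(W^f_xW^f_{xxx}-\tfrac12(W^f_{xx})^2\big)^s+O(\eps\eta^2/\Omega^2).
\]
Adding the two contributions, we obtain, modulo functions of $t$,
\[
W^s_{xx}+\sigma^s+\delta\rho^s=-\tfrac32\Omega^{-2}\big((W^f_{xx})^2\big)^s+O(\eps\eta^2/\Omega^2).
\]
Since $((W_{xx}^f)^2)^s=\frac12Q^4\eta^2(1+2u/R+O(R^{-2}))$, the slow part of \eqref{E3} reads
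\[
u=\tfrac23(V_w/V)^2(\eta_0/\eta)^2R^NS+O(R^{-1}).
\]
The remainder is a polynomial in $u$, so Lemma \ref{lem:it} solves this equation. Finally we cut off $W$ and $\sigma$ at $|t|=R^4$, which is a negligible change.

Between two windows, the canonical map is a small shear $\mathcal T_\beta$. If a junction $\mathcal D$ separates them, we replace it on the old bands by $\mathcal T_\beta\mathcal D\mathcal T_\beta^{-1}$. This is a junction with the same $r$.

\subsection{The beams}\label{sub:beam}
We now build a signed solution $h$ of \eqref{V}, for the potential $U+W$, with velocities in $[V/2,4V]$ and density $\sigma$. In the coordinates $(y,p)$ given by Lemma \ref{lem:nr} for $U$, the equation is
\[
(\partial_t+p\partial_y)h=\mathcal Lh:=\{k+W,h\}.
\]
We again use trigonometric polynomials in $\theta=Qy-\Omega t$, now measured in $L^1_pL^\infty_{t,y}$. We may apply $D^{-1}\partial_t$ and $D^{-1}\partial_y$ to the coefficients, and $\Gamma=(QD)^{-1}(\partial_p+t\partial_y)$ to the whole function. This class has the following properties.
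\begin{itemize}
\item The operator $\mathcal L$ is $O(\eps)$.
\item The forward Duhamel operator commutes with these derivatives and loses only $R^C$. We restart the fast part from zero in each window, and carry the slow part from one window to the next.
\item We have $\rho[h]=\int h\,dp+O(\eps h)$. The fast part of $\rho[h]$ decays rapidly in $t/D$, because $\int\Gamma^jh\,dp=(t\partial_y/QD)^j\int h\,dp$.
\end{itemize}
Let $\tilde\sigma$ be fast and rapidly decreasing in $t/D$. Then
\[
\mathcal B\tilde\sigma=\frac{|\partial_y|}{2\pi}\int\tilde\sigma(t+s,y+ps)\,ds
\]
solves the free transport equation. By Fourier inversion, it is $O(R^C\tilde\sigma)$ in our class, it is negligible unless $p$ is close to $V_w$, and its integral in $p$ is $\tilde\sigma$. Lemma \ref{lem:it} therefore provides $\tilde\sigma$ and $h=\mathcal B\tilde\sigma+(\partial_t+p\partial_y)^{-1}\mathcal Lh$ such that $\rho[h]^f=\sigma^f$.

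The slow part of the density is then automatically correct. Indeed, an integration by parts shows that $\int h(t,x,v)(v-p)^{-1}dv$ solves \eqref{E2} for $|p|\le\sqrt V$, with $\rho[h]$ in place of $\sigma$. Uniqueness in \eqref{lin} gives $\partial_x\rho[h]=\partial_x\sigma$, up to a negligible error.

\subsubsection*{Lines} At both ends of a window, $h$ is a free solution whose coefficients have frequencies $O(D)$. So its spatial mode $jQ+k$ is negligible unless
\[
|k|\le D^{3/2}\qquad\text{and}\qquad|(jQ+k)p-j\Omega|\le D^{3/2}.
\]
For $j=0$, this shows that the part carried to the next window is independent of $y$. For $j\ne0$, it confines $h$ to unit intervals centred at $V_w/(1+k/jQ)$. Since $j$ is bounded, distinct centres are at distance at least $cV/Q$. They lie within $O(V/D)$ of $V_w$.

We call \emph{lines} the pieces of $\mathcal B\tilde\sigma$ on these intervals. There are at most $R^C$ lines in all. Each has zero mean in $x$. At the centre of its window, it is $R^C\eta_0$ times a $D^5$-bounded function. What remains is to bring each line to its window without creating a residual elsewhere.

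\subsection{Carrying the beams through the earlier legs}
We say that a line is \emph{due} at time $\tau$ if, under free transport, it has the above bounds at time $\tau$. Its density is then negligible for $|t-\tau|\ge D^{10}$. A junction with $\alpha=0$ changes $\tau$ into $-\tau$. A junction with $\alpha$ linear in $v$ changes $\tau$ into any time we wish.

Number the lines by $m\ge1$, and put $T=D^{15}$. If the line $m$ is needed in leg $j$, we place it in $g_0^-$ in such a way that in leg $i<j$ it is due at time $(-1)^{j-i}mT$. On its interval we choose the junctions as follows.
\begin{itemize}
\item Before the junction which enters leg $j$, we take $r=1$ and $\alpha=0$.
\item At that junction, a linear $\alpha$ makes the line due at the centre of its window. We take $r=1$, except when $j=n$. In that case we take $r=1-Q^{-2}$ and multiply the modes beforehand by the bounded factors $r^{-|k|}$.
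\item At the later junctions we take $r=0$, which leaves only the mean.
\end{itemize}
The lines needed in leg $0$ are placed in $g_0^-$ directly.

\subsubsection*{Crossing the other windows} In a window $w$ which is not its own, a line has $|p-V_w|\ge V/2R$. On fast functions, $\partial_t+p\partial_x$ is then equal to $Q(p-V_w)\partial_\theta$ with relative error $O(DR/Q)$. On slow functions of zero mean, it is equal to $p\partial_x$ with relative error $O(D/V)$. So Lemma \ref{lem:it} solves the Hamilton-Jacobi equation, and reduces the Hamiltonian to a function of $(t,p)$, as in Lemma \ref{lem:nr}. The line has zero mean and is far from its due time, so its density is negligible. It only undergoes a small shear, which is known in advance and which we undo in $g_0^-$. The same holds for the non-homogeneous part of a line after its use.

\subsubsection*{Passing the due times} Consider the waiting lines which are due at positive times in leg $i$. Near the time $mT$, we let the line $m$ create its own potential $Y_m$.

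Work in the frame of that line, with origin of time $mT$. The mean $F_m$ of the rest of the plasma is constant on $|v|\le cV/Q$, and the remainder of that plasma has negligible density. By Lemma \ref{lem:nr}, we must solve, modulo functions of $t$,
\[
-\partial_x^2Y_m=\rho[h_m]-\sum_jc_j(F_m)B_j[Y_m],
\]
where $h_m$ is the line transported by $Y_m$. We use potentials which remain bounded under $D^{-5}\partial_t$, $D^{-5}\partial_x$ and $D^{-5}t\partial_x$. The density of a $D^5$-bounded state supported in $|v|\le1$ is of this type.

The right-hand side is the free density of the line plus $O(\eps Y)$, because $\eta_0$ is small and $c_j(F_m)=O(R^C(Q/V)^{j+1})$. The potentials $Y_{m'}$ with $m'<m$ shear the line $m$ and modify $F_m$, and these effects are also $O(\eps Y)$. So Lemma \ref{lem:it} gives all the $Y_m$ at once. They are $O(R^C\eta_0)$, and we cut them off at $|t|=D^{10}$.

Let $Y$ be their sum, in the original frame. We add $Y(t,x)$ to $U_i$, and its mirror image $Y(-t,-x)$ to $U_{i+1}$. At the junction in between, the lines in question are exactly reflected and all the means are preserved. By the symmetry $(t,x)\mapsto(-t,-x)$, the mirror image is again self-consistent, and it undoes the effect of $Y$ on these lines. On the other bands, the two shears cancel.

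Thus $Y$, the junction and the mirror image act together as the junction alone. In particular, every waiting line has zero mean during every window, as was assumed above.

A line due at a negative time in leg $i\ge1$ was due at a positive time in leg $i-1$, so it has just been treated. For the lines due at negative times in leg $0$, we perform the same construction backward in time. This changes $g_0^-$ by $O(R^C\eta_0)$. No waiting line is due at a positive time in leg $n-1$, so nothing is added to $U_n$ here.

\subsection{Conclusion of the proof of Proposition \ref{prop:beam}}
All the potentials are moderate. We add to $g_0^-$ the plateau $R^{-2}L^{-\ell}\varphi(v/L)$, where $\varphi$ is given by Lemma \ref{lem:plateau} and $L=R^C$ is large. By Lemma \ref{lem:nr}, its density stays constant up to a negligible error. We take $r=0$ where it is not constant. For $N=N(\ell)$ large, the plateau dominates the lines, so $g_0^-\ge0$.

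The sum of the transformed plasma, the beams and the plateau solves \eqref{V}, \eqref{P} and the junction relations up to negligible errors. We define the new legs by solving \eqref{V} exactly, with the new potentials and junctions. Since $L^\infty$ norms do not grow, the residual is negligible. The new bands are the intervals of the lines and the edges of the plateau. Properties (1)--(4) hold because the added potentials, the lines and $\chi$ are $R^{-N/2}$ times moderate functions.

It remains to bound the first derivatives of the histories. On the old bands, they are conjugate to the old histories by maps close to the identity, up to negligible errors. On the new bands, they are products of shears and of maps which are $R^{C-N/2}$-close to the identity, when written in the coordinates of Lemma \ref{lem:nr}. Before the last leg, all the shears are moderate. In the last leg, at most one factor is not a shear. So the size is at most $R^{CE}$. \qed

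\begin{Cor}\label{cor:tower}
Let an adapted relay have residual at most $R^{-N}$, with $R$ large. Then there is a tower with the same $n$ and with final time $t_*-1$, whose members satisfy (1) and (2) with $2/R$ in place of $1/R$.
\end{Cor}
\begin{proof}
Apply Proposition \ref{prop:beam}. Then multiply $r$ at the last junction by $1-R^{-M}$, which is a negligible change for $M$ large. We obtain a relay of some size $R_1$, with residual at most $R_1^{-N}$. Now iterate the proposition with $E=1$, at scales $R_{q+1}=R_q^{C_1}$.

For a given precision $R_q^{-M}$, the proof uses the bounds of size $R_q$ only up to a finite order, and only to control negligible errors. Thanks to the mollification, the objects it adds are moderate at every order, with constants depending only on $M$. These constants are absorbed by taking the absolute exponent $C_1$ large enough. So we may iterate with $M=C_1N+1$, and then let $M$ tend slowly to infinity with $q$.

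Properties (3) and (4) give the other two conditions in the definition of a tower, after dropping finitely many terms.
\end{proof}

\section{Removing the junctions}\label{sec:echo}
By property (1), all the legs below are bounded by a fixed multiple of $(1+|v|)^{-4}$. Fix a weakly open set $\mathcal O$. A state is \emph{good} if the solution of \eqref{V}--\eqref{P} starting from it enters $\mathcal O$. By weak continuity, this is an open condition among states with such a bound.

A tower is \emph{good} if, at some time $t_1\le t_*$, its last legs converge weakly to a good state along a subsequence. By weak continuity again, the same then holds at every earlier time.

\begin{Prop}\label{prop:echo}
If there is a good tower with $n\ge1$ junctions, there is a good tower with $n-1$ junctions. Its incoming states are as close as we wish, in $L^\infty$ with weight $(1+|v|)^\ell$, to that of a member of the given tower.
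\end{Prop}
\begin{proof}
Take the member of size $R_q$. Set $R=R_q^C$ with $C$ large, and $\lambda=R^{E}$ with $E$ large depending on $N$. Let $b=re^{i\alpha}$ describe the last junction, with $b=0$ for large $|v|$. Recall that $|b|\le1-1/R_q$.

\underline{Step one:} the kick. With $z=e^{iy}$, set $\Theta(y,v)=2\arg(1+b(v)z^{-2})$. This function has zero mean in $y$, and
\begin{equation}\label{blaschke}
e^{i(y+\Theta)}=z^{-1}\,\frac{z^2+b}{1+\bar bz^2}=bz^{-1}+\text{positive powers of }z .
\end{equation}
Let $K=-\lambda^{-1}\partial_y^{-1}\Theta$ and
\[
U^K(s,x)=\sum_l\frac{|l|}{2\pi}\int K_l(v)e^{il(x-vs)}dv .
\]
Then $\int U^K(s,y+vs)\,ds=K(y,v)$. We cut off $U^K$ at $|s|=R$, which is negligible.

We suppress the last junction, and continue leg $n-1$ with the potential
\[
U_{n-1}(t)+U^K(t-\lambda)+U_n(t-2\lambda).
\]

\underline{Step two:} the echoes. Put $s=t-\lambda$, $y=x-vs$ and $g=g^+_{n-1}$. Before the kick, $f=g(y-\lambda v,v)$. The kick changes $(y,v)$ by $(K_v,-K_y)+O(R^C\lambda^{-2})$. After it,
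\[
f=\sum_ke^{-ik\lambda v}\Big(g_k(v)e^{ik(y+\Theta)}+O(R^C/\lambda)\Big)=\sum_{k,l}g_{k,l}(v)\,e^{ilx-i(ls+k\lambda)v}.
\]
The coefficients are $R$-bounded, and are negligible unless $|k|,|l|\le R^{1/4}$. A term with $(k,l)\ne(0,0)$ is hidden, except near the time $s=-k\lambda/l$ when $l\ne0$. We centre a window at each such time in $[0,\lambda]$. These centres are at mutual distance at least $\lambda/R$. During the kick, the terms with $k\ne0$ are hidden and the term $k=0$ is $g_0+O(R^C/\lambda)$.

By \eqref{blaschke}, $g_{k,l}=O(R^C/\lambda)$ when $k>0$ and $l<-k$. These terms and their conjugates are exactly those which appear at times $0<s<\lambda$. So the residual is $O(R^C/\lambda)$ in all the windows before $t=2\lambda$.

The terms which appear at $t=2\lambda$ are those with $l=-k$. By \eqref{blaschke} again, $g_{k,-k}=b^kg_k+O(R^C/\lambda)$ for $k\ge0$. Their sum is therefore the incoming state $\mathcal D_{n-1}g=g_n^-$, centred at time $2\lambda$, up to $O(R^C/\lambda)$. In the last window it evolves into
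\[
f'=f_n(t-2\lambda)+O(R^C/\lambda).
\]

\underline{Step three:} the other terms in the last window. They have $R$-bounded amplitudes and phases $(k+l)\lambda\,v^-(t,x,v)$, where $k+l\ne0$ and $v^-$ is the velocity of the particle before the window. Since the flow is symplectic, $\partial_vv^-$ is the solution $J$ of
\[
\ddot J+\partial_x^2U_n\,J=0,\qquad J(-\infty)=1,\quad\dot J(-\infty)=0 .
\]
As $|\partial_x^2U_n|\lesssim(1+|t|)^{-3}$, there is a time $t_1\le t_*-1$, independent of $q$, such that $J\ge1/2$ up to time $2\lambda+t_1+1$. These terms are hidden until then, by non-stationary phase. We take $t_1$ so negative that $f_n(t_1)$ converges to a good state along a subsequence.

We have obtained a relay with $n-1$ junctions and final time $2\lambda+t_1+1$. It is adapted to the scale $R$, and its residual is at most $R^{-N}$. As $q\to\infty$, its state at time $2\lambda+t_1$ has the same weak limit as $f_n(t_1)$. We fix $q$ large and apply Corollary \ref{cor:tower}. Since being good is an open condition, the resulting tower is good.
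\end{proof}

\section{Consequences}\label{sec:end}
\subsection{Proof of Theorem \ref{thm:access}}
Fix $\delta$, $\ell$ and finitely many test functions $\phi_i(v)$ with $|\phi_i|\le1$. Take the relay of Proposition \ref{prop:ideal}, with $P$ large, and let
\[
\mathcal O=\Big\{f:\ \Big|\int\phi_i\,(\kappa^{-1}\cg f\cd-\nu)\,dv\Big|<4\delta\ \text{ for all }i\Big\}.
\]
Since $1/R=\kappa^3$ is much smaller than $\kappa\delta$, Corollary \ref{cor:tower} gives a good tower. Applying Proposition \ref{prop:echo} $n$ times, we get a good tower with no junction. Its incoming states satisfy
\[
|\kappa^{-1}g_0^--\tilde\mu|\le3\delta(1+|v|)^{-\ell}.
\]

Its fields are $O(|t|^{-3})$, uniformly in $q$. So for $t_0$ very negative, the velocities have changed arbitrarily little by time $t_0$, and the states at that time satisfy the same bound with $4\delta$. They are smooth, nonnegative and compactly supported. A subsequence of them converges to a good state, so one of them is good.

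The solution of \eqref{V}--\eqref{P} starting from that state enters $\mathcal O$. We rescale it by \eqref{scaling}. The result is $2\pi/P$-periodic in $x$, so it is weakly close to its mean when $P$ is large. A diagonal argument concludes the proof. \qed

\subsection{Proof of Theorem \ref{thm:class}}
Assume $\mu\ne\mu^*$, and set $e=\int v^2(\mu-\mu^*)\,dv>0$. For $a^2>e$, the profile
\[
\Big(1-\frac e{a^2}\Big)\mu^*+\frac e{2a^2}\big(\mu^*(\cdot+a)+\mu^*(\cdot-a)\big)
\]
is accessible from $\mu$. It tends to $\mu^*$ in $L^1$ as $a\to\infty$. Theorem \ref{thm:access} and a diagonal argument give $f^k(T_k)\rightharpoonup\mu^*$, so $\mu$ is unstable.

The converse is classical \cite{MP,BR}; we recall the argument. Let $\mu=\mu^*$ have mean $c$, let $\|f^k(0)-\mu\|\to0$, and let $h_k=f^k(t_k)$ for arbitrary times $t_k$. The initial fields tend uniformly to zero. Conservation of energy and momentum then gives
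\[
\limsup\iint(v-c)^2h_k\le\iint(v-c)^2\mu .
\]
Along a subsequence, $|\{h_k>s\}|\to|\{\mu>s\}|$ for almost every $s$. The strip $\{\mu>s\}$ minimizes $\iint(v-c)^2$ among the sets of the same measure, and minimizing sequences converge to it in measure. The layer cake formula and Fatou's lemma now give $h_k\to\mu$ in $L^1$. \qed

\appendix
\section{Proofs of the elementary lemmas}\label{app}
\begin{proof}[Proof of Lemma \ref{lem:it}]
For $u,w\in\mathfrak B$, the map $s\mapsto\mathcal N(u+sw)$ is a polynomial of bounded degree. By Lagrange interpolation at integer points, its coefficients belong to $R^{-1}\mathfrak B$. Hence $\mathcal N(u+R^{-j}w)-\mathcal N(u)\in R^{-j-1}\mathfrak B$, and each iteration gains a factor $R^{-1}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:nr}]
Set $v=p+\sum_{n\le n_0}B_np^{-n-1}$, where the $B_n(t,x)$ have zero mean and are defined by
\[
B_0=-\Phi,\qquad\partial_xB_n=-\partial_tB_{n-1}-\tfrac12\partial_x\sum_{i+j=n-2}B_iB_j .
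\]
By induction, $B_n=O(D^{n+1})$. By construction, $\partial_tv+\partial_x(v^2/2+\Phi)$ is negligible for $|p|\ge\Lambda$. So the generating function $xp+\partial_x^{-1}(v-p)$ gives coordinates in which the Hamiltonian is $\cg v^2/2\cd$, and the stated bounds follow. The density of $F(p)$ is $\int F\,\partial_pv\,dp$. An integration by parts gives the formula.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:plateau}]
Start from a monotone cutoff equal to $1$ on $[-L_0,L_0]$. Its coefficients $c_n$ are $O(1/L_0)$. The functionals $c_0,\dots,c_{n_0}$ are linearly independent on $C_c^\infty(1,2)$. So they can be cancelled by a correction of size $O(1/L_0)$ supported in $(1,2)$. For $L_0$ large, the result is nonnegative.
\end{proof}

\end{document}
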